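\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools,stmaryrd}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\BC}{\mathbf{C}}
\newcommand{\BK}{\mathbf{K}}
\newcommand{\BP}{\mathbf{P}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\SH}{\mathsf{H}}
\newcommand{\SE}{\mathsf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\avg}{avg}
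\newcommand{\res}{\mathbin{\llcorner}}

\title[Uniqueness of tangent cones with arbitrary singular sets]{Uniqueness of rigid tangent cones with arbitrary singular sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a multiplicity one tangent cone of an area-minimizing current, at a point or at infinity, is unique if it is quantitatively minimizing near its singular rays and its degree one Jacobi fields come from rotations. The dimension and codimension are arbitrary, and no structure is assumed of the singular set. We verify both hypotheses for an infinite family of quartic hypercones which are neither regular nor cylindrical.
\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be an $n$-dimensional area-minimizing current in $\R^N$, and suppose that the dilates $r_i^{-1}T$ converge to a cone $\BC$ for some $r_i\to0$ or $r_i\to\infty$. The uniqueness problem asks whether all other sequences of radii give the same limit.

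When $\BC$ is \emph{regular}, i.e. smooth away from $0$, and has multiplicity one, uniqueness was proved by Allard--Almgren \cite{AA81} under a condition on Jacobi fields, and by Simon \cite{Sim83a} in general. Edelen--Minter \cite{EM24} allowed any multiplicity in the class of immersed stable hypersurfaces. In these works the surface is a graph over whole annuli of $\BC$. This fails once the link of $\BC$ is singular. The distance from $T$ to $\BC$ may then concentrate along the singular rays, where the Jacobi equation does not see it.

Concentration has been controlled for particular singular sets. Simon \cite{Sim94} treated cylinders $\BC_0\times\R^k$ over strictly stable, strictly minimizing regular hypercones, under conditions on Jacobi fields. The non-integrable cylinders over quadratic cones were treated in \cite{Sze26,FTW26,Cyl26a,Cyl26b}. There are also results for certain polyhedral cones \cite{CES22} and special Lagrangian cones \cite{CL23,Li26}. All of these use an explicit model of $\BC$ near its singular set.

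In this paper we prove a uniqueness theorem which needs no such model. Let $\BC$ be a multiplicity one area-minimizing cone, and let $\Sigma$ be the regular part of its link. Write $d=\dist(\cdot,\spt\BC)$, and let $\rho$ be the regularity scale of $\BC$, extended to a $1$-Lipschitz function on $\R^N$ (see Section \ref{sec:prelim}). For a cylinder over a non-flat regular cone, $\rho$ is comparable to the distance from the axis.

\begin{defn*}
We call $\BC$ \emph{strongly minimizing} if there are $\lambda,r_0\in(0,1/2)$ such that
\begin{equation}\label{E:strong}
\|S\|(B_{r_0}(p))-\|\BC\|(B_{r_0}(p))\geq\lambda\int_{B_{r_0}(p)}\frac{d^2}{\rho^2}\,d\|S\|
\end{equation}
whenever $p\in\sing\BC\cap\del B_1$ and $S-\BC$ is an integral cycle with compact support in $B_{r_0}(p)$. We call $\BC$ \emph{rigid} if every Jacobi field $u$ on $\reg\BC$ which is homogeneous of degree one and satisfies $\int_\Sigma|u|^2\rho^{-2}<\infty$ has the form $(\Omega x)^\perp$ with $\Omega\in\mathfrak{so}(N)$.
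\end{defn*}

\begin{theorem}\label{thm:main-1}
Let $\BC$ be strongly minimizing and rigid. Let $T$ be an area-minimizing current without boundary in $B_1$ (resp. $\R^N\setminus\overline B_1$), and suppose $r_i^{-1}T\to\BC$ for some $r_i\to0$ (resp. $r_i\to\infty$). Then $r^{-1}T\to\BC$ as $r\to0$ (resp. $r\to\infty$). Moreover, for some $\alpha=\alpha(\BC)>0$,
\[
r^{-n-2}\int_{B_r\setminus B_{r/2}}d^2\,d\|T\|=O(r^{2\alpha})\qquad(\text{resp. }O(r^{-2\alpha})).
\]
\end{theorem}

\begin{remark*}
Condition \eqref{E:strong} asks nothing at the vertex, and it is empty for regular cones. It plays the role of strict stability and strict minimality (in the sense of \cite{HS85}) for the cross-section in \cite{Sim94}. Indeed, Niu \cite{Niu26} showed that for a regular hypercone these two properties together are equivalent to a distance-weighted inequality of this type. Such inequalities go back to De Philippis--Maggi \cite{DM14}. No calibration or barrier is assumed in Theorem \ref{thm:main-1}.
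\end{remark*}

Our second result is an unconditional application. Fix symmetric matrices $P_1,\dots,P_{10}$ on $\R^{32}$ with $P_iP_j+P_jP_i=2\delta_{ij}I$, and let them act on $\R^{32k}=\R^{32}\otimes\R^k$.

\begin{theorem}\label{thm:main-2}
For all sufficiently large $k$, the hypercone
\[
\BC_k=\Big\{x\in\R^{32k}:\ \sum_{i=1}^5\langle P_ix,x\rangle^2=\sum_{i=6}^{10}\langle P_ix,x\rangle^2\Big\}
\]
is area-minimizing, strongly minimizing and rigid. Hence the conclusions of Theorem \ref{thm:main-1} hold for $\BC_k$.
\end{theorem}

These are Riedler's pullbacks of the Simons cone, and they are known to minimize area; see \cite[Section 1.2]{Cui26}. The singular set of $\BC_k$ is the cone over a Clifford--Stiefel manifold \cite{FKM81} of dimension $32k-11$. To our knowledge, these are the first non-cylindrical area-minimizing hypercones with a positive-dimensional singular set in the link for which uniqueness is proved.

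\begin{remark*}
We do not settle the uniqueness problem in general. We prove no \L ojasiewicz inequality at singular links, so Theorem \ref{thm:main-1} does not cover non-rigid cones such as those in \cite{Sze26}. Unlike \cite{EM24}, we use minimality rather than stability, and we assume multiplicity one.
\end{remark*}

\textbf{Overview of the Proof.} Theorem \ref{thm:main-1} follows by a blow-up argument in the style of \cite{AA81,Sim94} from the next estimate, which does not require rigidity. Closeness is defined in Section \ref{sec:prelim}.

\begin{theorem}[Non-concentration estimate]\label{thm:nc}
Let $\BC$ be strongly minimizing. There are $\eps,C>0$, depending only on $\BC$, such that every area-minimizing $T$ which is $\eps$-close to $\BC$ in $A_{4,1/4}:=B_4\setminus\overline B_{1/4}$ satisfies
\[
\int_{A_{2,1/2}}\frac{d^2}{\rho^2}\,d\|T\|\leq C\int_{A_{4,1/4}}d^2\,d\|T\|.
\]
\end{theorem}

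To prove this we exchange $T$ and $\BC$ across a thin spherical shell, which produces one competitor for each of them. We interpolate where $T$ is a graph, and we cut the rest of $T$ with the isoperimetric inequality. The exchange costs a multiple of the integral of $d^2/\rho^2$ over the shell, plus a lower order term. Then \eqref{E:strong} and Widman's hole-filling trick give the estimate.

One difficulty is that $d$ does not detect multiplicity. Near the singular set, $T$ might cover part of $\BC$ twice, or not at all, while $d$ remains small. We control this by deducing from \eqref{E:strong} that each regular point is joined to unit scale by a path along which $\rho$ grows linearly. (Hardy inequalities and related connectivity properties of minimizing hypersurfaces have been studied by Lohkamp; see \cite{Loh18}.)

For Theorem \ref{thm:main-2} we let $k\to\infty$. The Jacobi operator then has a large cluster of small eigenvalues, many of which do not come from rotations. We show by second order perturbation theory that these are non-zero.

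\subsection{Organization}
Section \ref{sec:prelim} collects notation and the consequences of \eqref{E:strong} for $\BC$ itself. Theorem \ref{thm:nc} is proved in Section \ref{sec:estimates}, Theorem \ref{thm:main-1} in Section \ref{sec:proof-1}, and Theorem \ref{thm:main-2} in Section \ref{sec:proof-2}.

\section{Preliminaries and Notation}\label{sec:prelim}

All currents are locally integral, and $2\leq n<N$. We use the standard theory in \cite{Sim83b} freely: slicing, the isoperimetric inequality, monotonicity, compactness of minimizers, and Allard's theorem. We also use that the interior singular set of an area-minimizing $n$-current is countably $(n-2)$-rectifiable \cite{DMS23,KW23}. We count $0$ as a point of $\sing\BC$. Constants $C,c>0$ depend only on $\BC$ and may change between lines.

\subsection{The Regularity Scale}
For $z\in\reg\BC$, let $r(z)$ be the supremum of those $r\leq|z|$ such that, in $B_r(z)$, $\spt\BC$ agrees with the graph of a smooth function $f$ on $B_r(z)\cap(z+T_z\BC)$ with $|D^2f|\leq(100r)^{-1}$. Put $r(z)=0$ on $\sing\BC$ (cf. \cite{CN13}), and define
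\[
\rho(x):=\inf_{z\in\spt\BC}\big(|x-z|+r(z)\big).
\]
Then $\rho$ is $1$-Lipschitz, homogeneous of degree one, and positive off $\sing\BC$. Also $d\leq\rho\leq\dist(\cdot,\sing\BC)$ and $|A_\BC|\leq C/\rho$.

For a small $\eps_1=\eps_1(N)$, the nearest point projection to $\BC$ is smooth on $\{d<2\eps_1\rho\}$. Let $w$ be a locally Lipschitz normal field on $\reg\BC$ with $|w|/\rho+|\nabla w|\leq\eps_1$, and extend it by zero to $\sing\BC$. Then $w$ is $C\eps_1$-Lipschitz on $\spt\BC$. (Use the gradient bound if $|z-z'|<\rho(z)/2$, and the height bound otherwise.) So
\[
G_w:=(\mathrm{id}+w)_\#\BC
\]
has no boundary, and $\|G_w\|$ is the push-forward of $J(w)\|\BC\|$. Since $\BC$ is minimal, the Jacobian satisfies
\begin{equation}\label{E:jac}
|J(w)-1|\leq C(|\nabla w|^2+|w|^2/\rho^2).
\end{equation}

We say $T$ is \emph{$\eps$-close} to $\BC$ in a bounded open set $U$ if $T$ is area-minimizing without boundary in $U$, $\|T\|(U)\leq\|\BC\|(U)+1$, and $T-\BC=X+\del R$ in $U$ with $\M(X)+\M(R)\leq\eps$. As $\eps\to0$, masses and supports converge locally in $U$, and the convergence is smooth away from $\sing\BC$.

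We say $T$ is \emph{graphical at} $z\in\reg\BC$ if $T=G_u$ in $B_{\rho(z)/20}(z)$, for a smooth $u$ as above defined near this ball. Taking the first variation in the direction $\phi^2u$ gives
\begin{equation}\label{E:cacc}
\int\phi^2|\nabla u|^2\leq C\int(|\nabla\phi|^2+\phi^2/\rho^2)|u|^2
\end{equation}
for Lipschitz $\phi$ with compact support in the set of graphical points. The support of $\phi$ may also reach $\sing\BC$: cutting off on $\{\tau<\rho<2\tau\}$ costs $C\int_{\{\rho<2\tau\}}\phi^2|u|^2/\rho^2$, which tends to $0$ with $\tau$. In the same way, \eqref{E:cacc} holds for Jacobi fields with $u/\rho\in L^2$.

\begin{lemma}\label{lemma:graph}
Given $\Lambda$, the following holds for all small $\eps_0>0$. Let $z\in\reg\BC$ and $r=\rho(z)/10$. Let $T$ be area-minimizing without boundary in $B_r(z)$, with mass at most $\Lambda r^n$, and with $d\leq\eps_0\rho$ on $\spt T\cap B_r(z)$. If $T$ has the form $G_u$ in $B_{r/100}(z)$, then $T$ is graphical at $z$, and $|u|/\rho+|\nabla u|\leq C\eps_0$.
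\end{lemma}

\begin{proof}
Rescale so that $r=1$, and consider a sequence with $\eps_0\to0$. Along a subsequence, the rescaled cones converge smoothly to a connected minimal graph. By the constancy theorem, the currents converge to an integer multiple of it, and this integer is $1$ by the hypothesis on the small ball. Allard's theorem and interior estimates give the result.
\end{proof}

\subsection{Consequences of Strong Minimality}
From now until the end of Section \ref{sec:proof-1}, $\BC$ is strongly minimizing. Let $Q$ be its second variation form. In the next two lemmas $B=B_{r_0|p|}(p)$ with $p\in\sing\BC\setminus\{0\}$. By scaling, \eqref{E:strong} holds in $B$.

\begin{lemma}\label{lemma:hardy}
There is $\theta\in(0,1)$ such that:
\begin{enumerate}
\item[\textnormal{(i)}] $\int_\BC(|\nabla w|^2+|w|^2/\rho^2)\leq CQ(w)$ for normal fields $w$ compactly supported in $B\cap\reg\BC$;
\item[\textnormal{(ii)}] $\int_\BC\phi^2/\rho^2\leq C\int_\BC|\nabla\phi|^2$ for Lipschitz $\phi$ compactly supported in $B$;
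\item[\textnormal{(iii)}] $\|\BC\|(B_r(x)\cap\{\rho<\tau r\})\leq C\tau^{2+2\theta}r^n$ whenever $B_{4r}(x)\subset B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Taking $S=G_{tw}$ in \eqref{E:strong} and letting $t\to0$ gives $Q(w)\geq2\lambda\int|w|^2/\rho^2$. Together with $|A_\BC|\leq C/\rho$, this proves (i).

The normal parts $e_i^\perp$ of the coordinate vectors are Jacobi fields, so $\sum_iQ(\phi e_i^\perp)=(N-n)\int|\nabla\phi|^2$. This gives (ii) when $\phi$ vanishes near $\sing\BC$. By rectifiability, $\sing\BC$ is a countable union of sets of finite $\mathcal H^{n-2}$-measure. Since $\|\BC\|(B_r(x))\leq Cr^n$, each of these sets has zero $2$-capacity with respect to $\|\BC\|$, and so does their union. Now (ii) follows from Fatou's lemma.

Part (iii) is the usual self-improvement of Hardy's inequality. By (ii), $\int_{\BC\cap B_{2r}(x)}\rho^{-2}\leq Cr^{n-2}$. Apply (ii) again to $\eta(\rho+\sigma)^{-\theta}$, where $\eta$ cuts off between $B_r(x)$ and $B_{2r}(x)$. For small $\theta$ the term containing $\nabla\rho$ can be absorbed. Letting $\sigma\to0$ and using H\"older's inequality,
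\[
\int_{\BC\cap B_r(x)}\rho^{-2-2\theta}\leq Cr^{-2}\int_{\BC\cap B_{2r}(x)}\rho^{-2\theta}\leq Cr^{n-2-2\theta}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lemma:path}
There is $K\geq1$ with the following property. If $z\in\reg\BC$ and $B_{K\sigma}(z)\subset B$, then some path in $\reg\BC$ joins $z$ to a point with $\rho\geq\sigma$, and each point $z'$ of the path satisfies $|z'-z|\leq K\min\{\sigma,\rho(z')\}$.
\end{lemma}

\begin{proof}
We claim that there are $L>1>\delta>0$ such that, if $B_{4L\rho(z)}(z)\subset B$, then the component $\Gamma$ of $z$ in $\reg\BC\cap\{\rho>\delta\rho(z)\}\cap B_{L\rho(z)}(z)$ contains a point with $\rho=2\rho(z)$.

Rescale so that $\rho(z)=1$, and suppose that $\rho<2$ on $\Gamma$. Let $\chi(t)=\min\{1,(t-1)_+\}$, and put
\[
\phi=1_\Gamma\,\chi(\rho/\delta)\,\big(e^{-a|x-z|}-e^{-aL}\big).
\]
This function vanishes on the relative boundary of $\Gamma$. Parts (ii) and (iii) of Lemma \ref{lemma:hardy} give
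\[
\int\phi^2\leq4\int\frac{\phi^2}{\rho^2}\leq Ca^2\int\phi^2+Ce^{-2aL}L^n+C\delta^{2\theta}L^n.
\]
Fix $a\in(0,1)$ with $Ca^2\leq1/2$. For large $L$ and small $\delta$ we have $\int\phi^2\geq c$, because $\BC\cap B_{1/4}(z)\subset\Gamma$. Taking $L$ large and then $\delta$ small gives a contradiction, which proves the claim.

Now iterate the claim until $\rho\geq\sigma$. On the piece of the path starting where $\rho=2^j\rho(z)$, we have $|z'-z|\leq2^{j+1}L\rho(z)$ and $\rho(z')\geq2^j\delta\rho(z)$. So $K=6L/\delta$ works.
\end{proof}

\section{Estimates}\label{sec:estimates}

\begin{proof}[Proof of Theorem \ref{thm:nc}]
The estimate is trivial where $\rho\geq c$. So, after covering and rescaling, we may work in balls $B_s=B_s(p)$ about a singular point $p$, with \eqref{E:strong} valid in $B_4$ and $T$ as close to $\BC$ in $B_4$ as we wish. Put
\[
\CE(s):=\int_{B_s}\frac{d^2}{\rho^2}\,d\|T\|,\qquad D:=\int_{B_4}d^2\,d\|T\|.
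\]
We must show that $\CE(1)\leq CD$. By monotonicity, $\|T\|(B_r(x))\leq\Lambda r^n$ for $x\in B_3$ and $r\leq1$, where $\Lambda=\Lambda(\BC)$. Fix a small $\eps_0$ as in Lemma \ref{lemma:graph}, and define
\[
Y:=\{y\in\spt T\cap B_3:\ d(y)>\eps_0\rho(y)\},\qquad V_j:=\bigcup_{y\in Y}B_{2jK\rho(y)}(y).
\]
The lower mass bound in $B_{d(y)/2}(y)$ shows that
\begin{equation}\label{E:bad}
\rho(y)^n\leq C\int_{B_{\rho(y)}(y)}\frac{d^2}{\rho^2}\,d\|T\|\qquad\text{for }y\in Y.
\end{equation}
It also shows that $\bar\rho:=CD^{1/(n+2)}$ bounds both $d$ on $\spt T\cap B_3$ and $\rho$ on $Y$.

\emph{Step 1: $T$ is graphical at each $z\in(\reg\BC\cap B_{5/2})\setminus V_1$.} Take the path of Lemma \ref{lemma:path} with $\sigma=(10K)^{-1}$, and let $z'$ lie on it. The ball $B_{\rho(z')/10}(z')$ is contained in $B_3$. It contains no $y\in Y$, since otherwise
\[
|y-z|\leq(K+\tfrac1{10})\rho(z')<2K\rho(y).
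\]
By closeness, $T$ is graphical at the endpoint, where $\rho\geq\sigma$. Lemma \ref{lemma:graph} propagates this back along the path to $z$. The local graph functions agree on overlaps, and we call the resulting function $u$.

\emph{Step 2: decomposition of $T$.} Define
\[
\eta(z):=\inf_{y\in Y}\min\Big\{1,\Big(\frac{|z-y|}{2K\rho(y)}-1\Big)_+\Big\},
\]
with $\eta\equiv1$ if $Y$ is empty. Then $\eta=0$ on $V_1$ and $\eta=1$ off $V_2$. If $|z-y|<4K\rho(y)$ then $\rho(z)<(4K+1)\rho(y)$, and so $|\nabla\eta|\leq3/\rho$. Hence $w:=\eta u$ satisfies $|w|/\rho+|\nabla w|\leq C\eps_0$, and
\[
Z:=T-G_w
\]
has no boundary in $B_{9/4}$.

The measure $\|Z\|$ is concentrated on $V_3$. To see this, let $x\notin V_3\cup\sing\BC$ lie in $\spt T\cup\spt G_w$. Then $d(x)\leq C\eps_0\rho(x)$. If $B_{\rho(x)/10}(x)$ met $B_{4K\rho(y)}(y)$ for some $y\in Y$, we would have $\rho(x)\leq6K\rho(y)$, and so $x\in V_3$. Thus $\eta=1$ on $B_{\rho(x)/10}(x)$, and $T=G_w$ near $x$ by Step 1.

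\emph{Step 3: the mass of $Z$ in a shell.} Fix $1\leq s<t\leq2$, and put $h=t-s$ and $\ell=n(n+2)/2$. Our goal is
\begin{equation}\label{E:hole}
\CE(s)\leq C\big(\CE(t)-\CE(s)\big)+Ch^{-\ell}D.
\end{equation}
Since $\CE(s)\leq C$, we may assume that $\bar\rho\leq ch^{n/2}\leq ch$, with $c$ as small as we need. Consider the shells
\[
A^j:=\{s+jh/10<|x-p|<t-jh/10\},
\]
and put $\mu:=\|Z\|(A^3)$. From the balls $B_{6K\rho(y)}(y)$, $y\in Y$, which meet $A^3$, choose a disjoint subfamily whose fivefold enlargements cover all of them. Call the centers $y_i$. The chosen balls lie in $A^0$, so the upper mass bounds and \eqref{E:bad} give
\begin{equation}\label{E:mu}
\mu\leq C\sum_i\rho(y_i)^n\leq C\big(\CE(t)-\CE(s)\big).
\end{equation}
Each chosen ball lies in $\{\rho<7K\bar\rho\}$, and has $\|\BC\|$-measure at least $c\rho(y_i)^n$ because $d\leq\rho$. Therefore Lemma \ref{lemma:hardy}(iii) also gives $\mu\leq C\bar\rho^2\leq h^n$.

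Choose $\tau$ with $\del B_\tau\subset A^4$ such that $\del(Z\res B_\tau)$ is an integral cycle of mass at most $C\mu/h$. By the isoperimetric inequality it bounds a current $X$ in $\overline B_\tau$ with
\begin{equation}\label{E:fill}
\M(X)\leq C(\mu/h)^{n/(n-1)}=C\mu\,(\mu/h^n)^{1/(n-1)}\leq C\mu.
\end{equation}

\emph{Step 4: the exchange.} Let $\chi$ be a radial cutoff which passes from $1$ to $0$ across $A^4$, with $|\nabla\chi|\leq C/h$. As $|w|\leq\bar\rho\leq ch$, we may define
\[
S_1:=G_{\chi w}+Z\res B_\tau,\qquad S_2:=G_{(1-\chi)w}+Z\res(B_{9/4}\setminus B_\tau).
\]
On the inner side of $A^3$ we have $(S_1,S_2)=(T,\BC)$. On the outer side we have $(S_1,S_2)=(\BC,T)$, and we extend the currents accordingly beyond $B_{9/4}$. So $S_1-X$ is admissible in \eqref{E:strong}, and $S_2+X$ is a competitor for $T$. Using $d\leq\rho$, we obtain
\begin{align*}
\lambda\big(\CE(s)-\M(X)\big)&\leq\|S_1\|(B_2)+\M(X)-\|\BC\|(B_2),\\
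0&\leq\|S_2\|(B_2)+\M(X)-\|T\|(B_2).
\end{align*}
Add these inequalities. The masses cancel outside $A^3$. In $A^3$ we use
\[
\|S_1\|+\|S_2\|\leq\|G_{\chi w}\|+\|G_{(1-\chi)w}\|+\|Z\|,\qquad\|T\|\geq\|G_w\|-\|Z\|.
\]
The result is
\[
\lambda\CE(s)\leq3\M(X)+2\mu+\int_{\BC\cap A^4}\big(J(\chi w)+J((1-\chi)w)-J(w)-1\big).
\]
Apply \eqref{E:jac}, and then \eqref{E:cacc} with $\phi$ equal to $\eta$ times a cutoff between $A^4$ and $A^3$. This bounds the last integral by
\[
C\int_{\BC\cap A^3\cap\{\eta>0\}}(h^{-2}+\rho^{-2})|u|^2\leq Ch^{-2}D+C\big(\CE(t)-\CE(s)\big).
\]
Here we used that $z\mapsto z+u(z)$ maps the domain of integration injectively into $\spt T\cap A^0$, with $d(z+u(z))=|u(z)|$. Together with \eqref{E:mu} and \eqref{E:fill}, this proves \eqref{E:hole}.

Rearranging \eqref{E:hole} gives $\CE(s)\leq\vartheta\CE(t)+C(t-s)^{-\ell}D$ with $\vartheta=\vartheta(\BC)<1$. Choose $\beta<1$ with $\vartheta\beta^{-\ell}<1$, and iterate along the radii $2-\beta^j$, $j\geq0$. Since $\CE$ is bounded, we get $\CE(1)\leq CD$.
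\end{proof}

\section{Proof of Theorem \ref{thm:main-1}}\label{sec:proof-1}

In this section $\BC$ is also rigid. Write $\CA_L:=\{e^{-L}<|x|<e^L\}$ and $\|u\|_L^2:=\int_{\BC\cap\CA_L}|u|^2|x|^{-n-2}$.

\begin{lemma}\label{lemma:linear}
Let $L\geq4$, and let $u$ be a Jacobi field on $\reg\BC\cap\CA_L$ with $u/\rho\in L^2$. Then $\|u-(\Omega x)^\perp\|_2\leq Ce^{-cL}\|u\|_L$ for some $\Omega\in\mathfrak{so}(N)$.
\end{lemma}

\begin{proof}
Write the Jacobi operator as $\del_r^2+\frac{n-1}r\del_r+r^{-2}L_\Sigma$. Let $\mathcal W$ be the Hilbert space of normal fields on $\Sigma$ with $\int_\Sigma(|\nabla v|^2+|v|^2/\rho^2)<\infty$. Cutting off with functions of $\rho$ shows that compactly supported fields are dense in $\mathcal W$. The embedding $\mathcal W\subset L^2$ is compact, by Rellich's theorem and the bound $\int_{\{\rho<\tau\}}|v|^2\leq\tau^2\|v\|_{\mathcal W}^2$.

By Lemma \ref{lemma:hardy}(i) and a partition of unity $\sum\phi_i^2=1$,
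\[
\int(|\nabla w|^2+|w|^2/\rho^2)\leq CQ(w)+C\int|w|^2
\]
for $w$ compactly supported in $\reg\BC\cap\CA_1$. Taking $w=\psi(r)v$, we see that the form of $C-L_\Sigma$ is coercive on $\mathcal W$. So $L^2(\Sigma)$ has an orthonormal basis $\varphi_j\in\mathcal W$ with $-L_\Sigma\varphi_j=\mu_j\varphi_j$ and $\mu_j\to\infty$.

Write $u=r\sum_jf_j(\log r)\varphi_j$, so that $\|u\|_L^2=\sum_j\int_{-L}^Lf_j^2$. By \eqref{E:cacc}, $\nabla u\in L^2$ on smaller annuli. We may therefore test the Jacobi equation with $\psi(r)\varphi_j$, which gives
\[
f_j''+nf_j'=(\mu_j-n+1)f_j.
\]
For large $j$ this implies $(f_j^2)''\geq f_j^2$, and hence
\begin{equation}\label{E:mode}
\int_{-2}^2f_j^2\leq Ce^{-cL}\int_{-L}^Lf_j^2.
\end{equation}
Finitely many $j$ remain. If $\mu_j\neq n-1$, both characteristic roots have non-zero real part, and \eqref{E:mode} holds again. If $\mu_j=n-1$, then $f_j=a_j+b_je^{-nt}$, and \eqref{E:mode} holds with $f_j-a_j$ on the left. By rigidity, the sum of these terms $a_jr\varphi_j$ is a rotation field.
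\end{proof}

Let $H\subset SO(N)$ be the stabilizer of $\spt\BC$, with Lie algebra $\mathfrak h$. Put $\delta(g,g'):=\min_{h\in H}|gh-g'|$ and $d_g(x):=d(g^{-1}x)$, so that $|d_g-d_{g'}|\leq\delta(g,g')|x|$. If $\Omega x$ is tangent to $\reg\BC$, then its flow preserves the current $\BC$, by the homotopy formula. Thus $\Omega\mapsto(\Omega x)^\perp$ is injective on $\mathfrak h^\perp$, even after restriction to a suitable compact piece of $\reg\BC\cap\CA_1$. It follows that, if $T$ is sufficiently close to $\BC$ in $\CA_2$,
\begin{equation}\label{E:rot}
\delta(g,g')^2\leq C\int_{\CA_1}(d_g^2+d_{g'}^2)\,d\|T\|\qquad\text{for all }g,g'\in SO(N).
\end{equation}
Indeed, the right side is bounded below unless both $g$ and $g'$ are near $H$. In that case we write $T$, $g\BC$ and $g'\BC$ as graphs over the compact piece and use the injectivity.

Define the excess at scale $e^s$ by
\[
\mathbf e(s)^2:=\min_{g\in SO(N)}\int_{e^s\CA_2}d_g^2\,|x|^{-n-2}\,d\|T\|,
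\]
and let $g_s$ attain the minimum. At scales where $T$ is close to a rotation of $\BC$, \eqref{E:rot} gives
\begin{equation}\label{E:drift}
\delta(g_s,g_{s'})\leq C(\mathbf e(s)+\mathbf e(s'))\qquad\text{for }|s-s'|\leq1.
\end{equation}

\begin{prop}\label{prop:decay}
There are $L,\eps>0$ such that $\mathbf e(0)\leq\frac12\sup_{|s|\leq L}\mathbf e(s)$ whenever $T$ is $\eps$-close to a rotation of $\BC$ in $\CA_{L+3}$.
\end{prop}

\begin{proof}
Fix a large $L$, and suppose that the conclusion fails for a sequence $T_i\to\BC$. Let $m_i>0$ be the supremum for $T_i$. Then $m_i\to0$. By \eqref{E:rot}, we may rotate $T_i$ slightly so that $g_0=I$. Summing \eqref{E:drift}, for large $i$ we get
\[
\int_{\CA_L}d^2|x|^{-n-2}\,d\|T_i\|\leq CL^3m_i^2,
\]
with $C$ independent of $L$. Theorem \ref{thm:nc} then gives
\begin{equation}\label{E:blowup}
\int_{\CA_{L-2}}\frac{d^2}{\rho^2}\,d\|T_i\|\leq C(L)m_i^2.
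\end{equation}
On an exhaustion of $\reg\BC\cap\CA_L$, $T_i$ is the graph of some $u_i$. A subsequence of $u_i/m_i$ converges smoothly to a Jacobi field $u$ with $\|u\|_{L-2}\leq CL^{3/2}$. By \eqref{E:blowup}, $u/\rho\in L^2(\CA_{L-2})$.

Take $\Omega$ from Lemma \ref{lemma:linear}, and let $g^i=\exp(m_i\Omega)$. On $\CA_2$ we have $d_{g^i}\leq d+C|\Omega|m_i$. Hence, by \eqref{E:blowup},
\[
\limsup_{i\to\infty}m_i^{-2}\int_{\CA_2\cap\{\rho<\tau\}}d_{g^i}^2\,d\|T_i\|\leq C(L)\tau^2+C|\Omega|^2\|\BC\|(\CA_3\cap\{\rho\leq\tau\}),
\]
which tends to $0$ with $\tau$. On $\{\rho\geq\tau\}$, the function $d_{g^i}/m_i$ evaluated on the graph converges to $|u-(\Omega x)^\perp|$. Therefore
\[
\tfrac12\leq\|u-(\Omega x)^\perp\|_2\leq CL^{3/2}e^{-cL},
\]
which is false for large $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main-1}]
Consider first $r\to0$. The tangent cones of $T$ at $0$ form a compact connected set. If one of them is close to a rotation of $\BC$, then its excess is constant in $s$, and so vanishes by Proposition \ref{prop:decay}. This cone is therefore supported in a nearby rotation of $\BC$. It equals that rotation as a current, by Step 1 of Section \ref{sec:estimates} with $Y=\emptyset$. By connectedness, every tangent cone is a rotation of $\BC$.

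So Proposition \ref{prop:decay} applies to $T$ at all small scales. The function $m(s):=\sup_{s'\leq s}\mathbf e(s')$ is finite, and $m(s)\leq\frac12m(s+L)$ for all sufficiently negative $s$. Hence $\mathbf e(s)=O(e^{\alpha s})$, with $\alpha=(\log2)/L$.

By \eqref{E:drift}, $g_s$ converges in $SO(N)/H$ at the same rate. Since $r_i^{-1}T\to\BC$, \eqref{E:rot} shows that the limit is the coset $H$. This gives the stated estimate. It also shows that every tangent cone lies in the $H$-orbit of the current $\BC$. That orbit is finite, so by connectedness $\BC$ is the only tangent cone.

For $r\to\infty$, the monotonicity formula on $B_r\setminus B_2$ has an extra boundary term of the form $\mathrm{const}\cdot r^{-n}$ (cf. \cite[Section 4]{EM24}). So the mass ratios are bounded, and the blow-downs form a compact connected set of cones in $\R^N\setminus\{0\}$. The argument above applies with $s$ replaced by $-s$.
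\end{proof}

\section{Proof of Theorem \ref{thm:main-2}}\label{sec:proof-2}

Let $N=32k$, $\BC=\BC_k$, $P_v=\sum v_iP_i$, and $q_i(x)=\langle P_ix,x\rangle$. Then
\[
P_v^2=|v|^2I,\qquad\operatorname{tr}P_v=0,\qquad\nabla q_i\cdot\nabla q_j=4|x|^2\delta_{ij},\qquad|q|\leq|x|^2.
\]
Write $z=(z_+,z_-)\in\R^5\times\R^5$ and $\mathsf Jz=(z_+,-z_-)$. Let $\BK=\{|z_+|=|z_-|\}$ be the Simons cone, with unit normal $\nu=\mathsf Jz/|z|$. Then $\BC=q^{-1}(\BK)$, oriented as the boundary of $E=\{|q_+|<|q_-|\}$. Its unit normal is $P_\nu x/|x|$, and its singular set is the cone over $M:=\{|x|=1,\ q=0\}$.

\subsection{Strong Minimality}
We pull back the subcalibration of \cite{DP09}. With $X=|z_+|^2$ and $Y=|z_-|^2$, let $\tilde\nu=(Xz_+,-Yz_-)/\sqrt{X^3+Y^3}$. Then
\[
\dv\tilde\nu=\frac{X-Y}{\sqrt{X^3+Y^3}}\Big(7-\frac{3(X+Y)(X^2+Y^2)}{X^3+Y^3}\Big),\qquad z\cdot\tilde\nu=\frac{(X-Y)|z|^2}{\sqrt{X^3+Y^3}},
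\]
and the factor in parentheses is at least $1$. The unit field $\xi=P_{\tilde\nu(q)}x/|x|$ lies in $W^{1,1}_{\rm loc}$, is smooth off $\sing\BC$, and extends the normal of $\BC$. We have $\dv\xi=2|x|\dv\tilde\nu-q\cdot\tilde\nu/|x|^3$. So $\dv\xi$ is negative in $E$ and positive outside $\overline E$, and
\[
|\dv\xi|\geq|x|\,|X-Y|/|q|^3.
\]
Since $q$ is a submersion away from $0$, near $M$ we have $\rho\geq c|q|$ and $d\leq C|X-Y|/|q|$. Thus $|\dv\xi|\geq cd/\rho^2$ there. As $|\nabla(d^2/\rho^2)|\leq4d/\rho^2$, for small $\lambda$ the field $\xi':=(1-\lambda d^2/\rho^2)\xi$ has divergence of the same sign near $M$.

Let $S$ be a competitor in a small ball $B$ centered on $M$. By the decomposition theorem for codimension one currents, $\|S\|\geq\|\del\llbracket F\rrbracket\|$ for a set $F$ with $F\triangle E\Subset B$. Hence
\[
\int_B\Big(1-\lambda\frac{d^2}{\rho^2}\Big)d\|S\|\geq\int_{\del^*F\cap B}\xi'\cdot\nu_F=\|\BC\|(B)+\int(1_F-1_E)\dv\xi'\geq\|\BC\|(B).
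\]
This is \eqref{E:strong}. The same computation with $\lambda=0$ works in every ball, so $\BC$ minimizes area.

It remains to prove rigidity. \emph{From now on, constants are independent of $N$.}

\subsection{The Jacobi Operator}
Degree one Jacobi fields correspond to the kernel of $\CL:=\Delta_\Sigma+|A|^2+N-2$. By \eqref{E:cacc}, those in the definition of rigidity lie in the form domain $\mathcal W$ of Lemma \ref{lemma:linear}.

Let $\BP_i=(P_ix)\cdot\nabla$. On quadratic forms $\langle Bx,x\rangle$, it acts by $\BP_iB=P_iB+BP_i$. Let $W$ be the space of symmetric matrices orthogonal to $I,P_1,\dots,P_{10}$, with the Frobenius norm. Each $\BP_i$ is a symmetric operator on $W$ of norm at most $2$. For $\varphi$ a function on $\BK$ and $p$ a quadratic form in $W$, direct differentiation gives, with $r=|x|$ and $\SE=z\cdot\nabla$,
\begin{align*}
|A_\BC|^2&=4r^2|A_\BK|^2+(N-2)r^{-2},&\Delta_\BC\varphi(q)&=4r^2\Delta_\BK\varphi+2r^{-2}\SE\varphi,\\
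\nabla^\BC\varphi(q)\cdot\nabla p&=2\textstyle\sum_i(\nabla^\BK\varphi)_i\BP_ip,&\Delta_\BC p&=-r^{-2}(\BP_\nu^2-2)p.
\end{align*}
Put $h=N^{-1/2}$, $z=h\zeta$, $t=|\zeta|$, and in the variable $\zeta\in\BK$ let
\[
\SH:=4(\Delta_\BK+8t^{-2})-2\SE.
\]
We identify a $W$-valued function $\varphi(\zeta)$ with the function $\langle\varphi(q(x)/h)x,x\rangle$ on $\Sigma$. Subtracting the radial part of $\Delta_\BC$, we obtain the exact formulas
\begin{align}
h^2\CL&=\SH+2-h^2(2\SE-2)^2&&\text{on scalar functions of }\zeta,\label{E:L0}\\
h^2\CL&=\SH+4h\,\BP\cdot\nabla^\BK-h^2(\BP_\nu^2+4\SE^2)&&\text{on $W$-valued functions of }\zeta.\label{E:L2}
\end{align}

We take the Friedrichs extension of $\SH$ for the probability measure on $\BK$ proportional to $e^{-t^2/4}$. Its eigenfunctions are
\begin{equation}\label{E:laguerre}
t^\gamma L_j^{(\gamma+7/2)}(t^2/4)\,Y_{l,l'},\qquad\gamma(\gamma+7)=2l(l+3)+2l'(l'+3)-8.
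\end{equation}
Here $L_j^{(\cdot)}$ is a Laguerre polynomial, $Y_{l,l'}$ is a spherical harmonic of bidegree $(l,l')$ on $S^4\times S^4$, and $\gamma$ is the larger root. The eigenvalue is $-2g$, where $g=\gamma+2j$. The four smallest values of $\gamma$ are
\[
\gamma_0=\tfrac{\sqrt{17}-7}2,\qquad0,\qquad1,\qquad\gamma_2=\tfrac{\sqrt{97}-7}2,
\]
for the bidegrees $(0,0)$, $(1,0)$, $(1,1)$, $(2,0)$ and their transposes. The eigenspace $g=0$ is spanned by the ten functions $\nu_i$. The eigenspace $g=1$ consists of the $25$ rotation fields of $\BK$. These lift to rotation fields of $\BC$, generated by the matrices $P_iP_j$.

\begin{lemma}\label{lemma:count}
There is $\delta>0$ such that, for large $N$, $h^2\CL$ has at most $10\dim W+25$ eigenvalues in $(-\delta,\delta)$, counted with multiplicity. Moreover, let $\mathcal F$ be a fixed finite-dimensional space of smooth functions on $\BK\setminus\{0\}$ which are $O(t^{\gamma_0})$ at $0$ and grow polynomially. Then, uniformly over $\varphi\in\mathcal F\otimes W$,
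\begin{equation}\label{E:norms}
\avg_\Sigma\langle\varphi x,x\rangle^2=(2+o(1))N^{-2}\|\varphi\|^2\qquad\text{as }N\to\infty,
\end{equation}
where $\|\cdot\|$ is the Gaussian $L^2$ norm.
\end{lemma}

\begin{proof}
We first describe $M$ (cf. \cite{FKM81}). At $y\in M$, the vectors $y,P_1y,\dots,P_{10}y$ are an orthonormal normal frame. For a unit $\omega\in\R^{10}$, $T_yM$ is the orthogonal sum of $\{P_vP_\omega y:v\perp\omega\}$ and two spaces of dimension $N/2-10$ on which $P_\omega=\pm1$. So $M$ is minimal in the sphere. For a homogeneous polynomial $p$ of degree $m$ it follows that
\[
-\Delta_Mp=m(m+N-22)p+\textstyle\sum_i\BP_i^2p-\Delta p.
\]
On such polynomials, $\BP_i$ is symmetric with norm at most $m$ for the Fischer inner product. Thus $-\Delta_M$ is triangular with respect to degree, and the eigenvalues arising in degree $m$ lie in $m(m+N-22)+[0,10m^2]$. At most $\dim W$ of them arise in degree $2$.

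The $P_i$ and $O(k)$ generate an irreducible group of symmetries of $M$, so $\avg_My\otimes y=I/N$. For $p=\langle By,y\rangle$ with $B\in W$, we have $|\nabla^Mp|^2=4|By|^2-4p^2-\sum_i(\BP_ip)^2$. Comparing with the eigenvalues $2N+O(1)$ on $W$, we get first $\avg_Mp^2\leq C|B|^2/N^2$, and then
\begin{equation}\label{E:fiber}
\avg_Mp^2=(2+O(N^{-1}))|B|^2/N^2.
\end{equation}

Next, parametrize $\Sigma\cap\{|q|<1\}$ by $(y,z)\in M\times(\BK\cap\{0<|z|<1\})$ through
\[
x=(\cos\tau+\sin\tau\,P_\omega)y,\qquad z=q(x)=\sin(2\tau)\,\omega.
\]
By the splitting of $T_yM$, the metric is $(1+O(|z|))(g_M+\frac14g_\BK)$ for $|z|\leq1/2$. The volume form is exactly a constant times $(1-|z|^2)^{(N-22)/4}dy\,dz$. In the variable $\zeta$ this weight converges locally uniformly to $e^{-t^2/4}$, and it is at most $e^{-t^2/5}$ for large $N$. For fixed $z$ and $B\in W$, $\langle Bx,x\rangle$ is a trace-free quadratic form in $y$ with matrix $B+O(|z||B|)$. So \eqref{E:fiber} and dominated convergence give \eqref{E:norms}.

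On $\{t<R\}$, we compare the form of $-h^2\CL$ with that of $-\SH-2-h^2\Delta_M$. The potentials differ by $o(1)$, and the Dirichlet integrals and measures differ by factors $1+o(1)$. The singular potential is absorbed by Hardy's inequality on $\BK$, as $8<49/4$. So, by min-max, their Dirichlet eigenvalues below any fixed bound differ by $o(1)$.

On $\{t>15\}$, \eqref{E:L0} gives $h^2\CL t^4\leq(208t^{-2}-6)t^4\leq-5t^4$. Hence $-h^2\CL\geq5$ for functions supported there. A partition of unity $\chi_1^2+\chi_2^2=1$ across $\{R/2<t<R\}$ changes the form by $O(R^{-2})$ times the $L^2$ norm squared. Let $N\to\infty$ and then $R\to\infty$. We find that the eigenvalues of $-h^2\CL$ below $1/2$ agree, with multiplicity and up to $o(1)$, with the numbers $2g+m-2$. These form a discrete set, and they vanish only for $(g,m)=(1,0)$ and $(0,2)$. This proves the count.
\end{proof}

\subsection{The Small Eigenvalues}
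For $B=(B_1,\dots,B_{10})\in W^{10}$, put
\[
u_B:=\sum_i\nu_iB_i,\qquad s_{ij}:=\tfrac12(\BP_iB_j+\BP_jB_i)\in W.
\]
Let $s_\pm$ be the diagonal $5\times5$ blocks of $s$, with traces $\tau_\pm\in W$ and trace-free parts $s_\pm^\circ$. Let $s_\times$ be the upper right block. With $\omega=\zeta/t$, we have $\nabla^\BK\nu=t^{-1}(\mathsf J-\omega\otimes\nu-\nu\otimes\omega)$. Therefore
\begin{equation}\label{E:a}
a:=\BP\cdot\nabla^\BK u_B=t^{-1}\big(\tfrac45(\tau_+-\tau_-)-2\sigma\big),\qquad\sigma:=s(\omega,\nu)-\tfrac1{10}(\tau_+-\tau_-).
\end{equation}
The function $\sigma$ has bidegrees $(2,0)$ and $(0,2)$. Averaging over $S^4\times S^4$ gives
\begin{equation}\label{E:avg}
\|\sigma\|^2=\tfrac1{70}(|s_+^\circ|^2+|s_-^\circ|^2),\qquad\|s(\nu,\nu)\|^2=\tfrac1{100}|\tau_++\tau_-|^2+\tfrac1{25}|s_\times|^2+\|\sigma\|^2.
\end{equation}

In particular $a\perp\ker\SH$, and we set $u_1=-4\SH^{-1}a$. By the radial ODE, $u_1$ and its scale-invariant derivatives are $O(t^{\gamma_0})$ at $0$ and grow polynomially. Define a linear map $\mathcal Q$ on $W^{10}$ by requiring $u_{\mathcal QB}$ to be the projection of $4\BP\cdot\nabla^\BK u_1-\BP_\nu^2u_B$ to $\ker\SH$.

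\begin{lemma}\label{lemma:form}
The map $\mathcal Q$ is symmetric. There are constants $8<\Theta<8.1$ and $7.5<\Theta'<8$, independent of $N$, such that
\begin{equation}\label{E:form}
100\langle u_B,u_{\mathcal QB}\rangle=\Theta|\tau_+-\tau_-|^2-|\tau_++\tau_-|^2-4|s_\times|^2-\tfrac{10}7\Theta'(|s_+^\circ|^2+|s_-^\circ|^2).
\end{equation}
\end{lemma}

\begin{proof}
The adjoint of $\BP\cdot\nabla^\BK$ is $-\BP\cdot\nabla^\BK+\frac12\BP_\zeta$. So, with $v:=\BP_\zeta u_B$,
\[
\langle u_B,u_{\mathcal QB}\rangle=-\|s(\nu,\nu)\|^2+\langle16a-8v,\SH^{-1}a\rangle.
\]
We have $\SH v=8a-2v$. Hence the components in the eigenspace $-2g$ satisfy $(1-g)v_g=4a_g$. The function $a$ has no component with $g=0$ or $g=1$, and so
\[
\langle16a-8v,\SH^{-1}a\rangle=8\sum_g\psi(g)\|a_g\|^2,\qquad\psi(g):=\frac{1+g}{g(1-g)}.
\]
The same computation with two different elements of $W^{10}$ shows that $\mathcal Q$ is symmetric.

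We have $\|t^{-1}\|^2=1/14$. Use the classical integral $\int_0^\infty x^{b-1}e^{-x}L_j^{(\beta)}(x)\,dx=\Gamma(b)(\beta+1-b)_j/j!$. It shows that the squared coefficients of $t^{-1}Y_{l,l'}$ in the normalized basis \eqref{E:laguerre} are proportional to $w_j$, where
\[
w_0=1,\qquad\frac{w_{j+1}}{w_j}=\frac{(j+\frac{\gamma+1}2)^2}{(j+1)(j+\gamma+\frac92)}.
\]
Put $\kappa(\gamma):=\sum_jw_j\psi(\gamma+2j)\big/\sum_jw_j$. By \eqref{E:a} and \eqref{E:avg}, formula \eqref{E:form} holds with
\[
\Theta=\tfrac{256}7\kappa(\gamma_0),\qquad\Theta'=1-\tfrac{16}7\kappa(\gamma_2).
\]

To estimate these, note that
\[
jw_j-(j+1)w_{j+1}=c_jw_j,\qquad c_j:=\frac{7j/2-(\gamma+1)^2/4}{j+\gamma+9/2},
\]
and that $c_j$ is positive and increasing for $j\geq1$. Thus $w_j\leq\sum_{i\geq j}w_i\leq jw_j/c_j$. Also $\psi$ is negative and increasing on $(1,\infty)$. The values we need, to within one unit in the last digit, are:
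\[
\begin{array}{c|l|l|l}
\gamma&w_0,w_1,\dots&\psi(\gamma),\psi(\gamma+2),\dots&\text{tail}\\\hline
\gamma_0&1,\ .01570,\ .00118&.12500,\ 6.3423,\ -.8904&\sum_{j\geq2}w_j<.00172\\
\gamma_2&1,\ .24803,\ .08765,\ .03804&-4.0102,\ -.5329,\ -.2677,\ -.1766&\sum_{j\geq3}w_j<.1129
\end{array}
\]
They give $0.219<\kappa(\gamma_0)<0.221$ and $2.87<-\kappa(\gamma_2)<3.05$, which imply the stated bounds.
\end{proof}

The form \eqref{E:form} is indefinite, so we need the Clifford relations to find its kernel.

\begin{lemma}\label{lemma:kernel}
If $\mathcal QB=0$, then $u_B$ is a rotation field of $\BC$. If $B\perp\ker\mathcal Q$, then $|\mathcal QB|\geq c|B|$.
\end{lemma}

\begin{proof}
Write $B_i=\frac12P_iT_i$. The monomials $\Gamma$ in the $P_i$ form an orthogonal basis of the $32\times32$ matrices. Suppose that every $T_i$ lies in $\Gamma\otimes\R^{k\times k}$, and let $\mathcal I$ be the set of $i$ for which $P_i$ commutes with $\Gamma$. Then $T_i$ is symmetric for $i\in\mathcal I$, and skew otherwise. Up to symmetry, the only non-zero entries of $s$ are
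\[
s_{ii}=T_i\ \ (i\in\mathcal I),\qquad s_{ij}=\tfrac12P_jP_iT_i\ \ (i\in\mathcal I,\ j\notin\mathcal I),\qquad s_{ij}=\tfrac12P_jP_i(T_i-T_j)\ \ (i,j\notin\mathcal I).
\]
So \eqref{E:form} splits into blocks indexed by $\Gamma$. Each block splits again between the indices inside and outside $\mathcal I$. Only finitely many forms occur, independently of $k$, which gives the lower bound on $(\ker\mathcal Q)^\perp$.

On the indices outside $\mathcal I$ the form is non-positive. It vanishes only when these $T_i$ all equal one skew matrix $T$. Then $B_i=\frac14[P_i,T]$ for all $i$, and $u_B=\frac12\langle P_\nu x,Tx\rangle$ is a rotation field.

It remains to show that the form is non-degenerate on the indices in $\mathcal I$. These $T_i$ range independently over a common space. Let $\mathcal I$ contain $a$ indices $\leq5$ and $b$ indices $>5$. The deviations of the $T_i$ from their means $\tau_+/a$ and $\tau_-/b$ decouple, and contribute a negative definite form. The means contribute
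\[
-U_{ab}|\tau_+|^2-U_{ba}|\tau_-|^2-2(\Theta+1)\langle\tau_+,\tau_-\rangle,\qquad U_{ab}:=\frac{\Theta'(5-a)+5-b}a+1-\Theta,
\]
where $\tau_+$ is absent if $a=0$, and $\tau_-$ is absent if $b=0$. By Lemma \ref{lemma:form},
\[
U_{1b}>22.9,\qquad4.1<U_{2b}<7.5,\qquad-7.1<U_{ab}<0\quad(a\geq3).
\]
In particular $U_{ab}\neq0$, which settles the case $ab=0$. Otherwise we may assume $1\leq a\leq b$, and we need $U_{ab}U_{ba}\neq(\Theta+1)^2$. The latter number lies in $(81,83)$. The product is less than $57$ if $a\geq2$, negative if $a=1$ and $b\geq3$, and greater than $93$ if $a=1$ and $b\leq2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main-2}]
Fix a small $\eta>0$, and let $B\perp\ker\mathcal Q$. By the definition of $\mathcal Q$, we can choose $u_2$, linear in $B$, with
\[
\|\SH u_2+4\BP\cdot\nabla^\BK u_1-\BP_\nu^2u_B-u_{\mathcal QB}\|\leq\eta|B|.
\]
The source here involves a fixed finite set of scalar functions. So we may take $u_2$ to be a combination of a fixed finite set of the eigenfunctions \eqref{E:laguerre}, with coefficients in $W$ of size at most $C(\eta)|B|$. Put $\tilde u_B:=u_B+hu_1+h^2u_2$, which lies in the domain of $\CL$. Normalize the $L^2(\Sigma)$ norm according to \eqref{E:norms}. Since $\SH u_B=\SE u_B=0$, \eqref{E:L2} gives, for large $N$,
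\begin{equation}\label{E:quasi}
\|\CL\tilde u_B-u_{\mathcal QB}\|_{L^2(\Sigma)}\leq2\eta|B|.
\end{equation}

Let $\mathcal R$ be the span of the fields $u_B$ with $B\in\ker\mathcal Q$ and the $25$ rotation fields lifted from $\BK$. The latter are orthogonal to all $W$-valued functions, which have mean zero on the fibers of $q$. By Lemma \ref{lemma:kernel}, $\mathcal R$ consists of rotation fields. By \eqref{E:norms}, the space
\[
\mathcal V:=\mathcal R+\{\tilde u_B:B\perp\ker\mathcal Q\}
\]
has dimension $10\dim W+25$, and $\|h^2\CL f\|\leq Ch^2\|f\|$ for $f\in\mathcal V$. Let $\Pi$ be the spectral projection of $h^2\CL$ for the interval $(-\delta,\delta)$. Then $\Pi$ is injective on $\mathcal V$. By Lemma \ref{lemma:count}, it maps $\mathcal V$ onto its whole range.

So each element of $\ker\CL$ has the form $f+\Pi\tilde u_B$, with $f\in\mathcal R$ and $B\perp\ker\mathcal Q$. Applying $\CL$ gives $\Pi\CL\tilde u_B=0$. By \eqref{E:L2}, $\|h^2\CL u_{\mathcal QB}\|\leq Ch|B|$, and hence $\|(1-\Pi)u_{\mathcal QB}\|\leq Ch|B|$. Combining this with \eqref{E:quasi} and Lemma \ref{lemma:kernel},
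\[
c|B|\leq\|u_{\mathcal QB}\|_{L^2(\Sigma)}\leq(2\eta+Ch)|B|.
\]
For $\eta$ small and $N$ large, this forces $B=0$. Therefore $\ker\CL=\mathcal R$, and $\BC_k$ is rigid.
\end{proof}

\begin{thebibliography}{FTW26}

\bibitem[AA81]{AA81} W. K. Allard and F. J. Almgren, \emph{On the radial behavior of minimal surfaces and the uniqueness of their tangent cones}, Ann. of Math. \textbf{113} (1981).

\bibitem[CES22]{CES22} M. Colombo, N. Edelen, and L. Spolaor, \emph{The singular set of minimal surfaces near polyhedral cones}, J. Differential Geom. \textbf{120} (2022).

\bibitem[CL23]{CL23} T. Collins and Y. Li, \emph{Uniqueness of some cylindrical tangent cones to special Lagrangians}, Geom. Funct. Anal. \textbf{33} (2023).

\bibitem[CN13]{CN13} J. Cheeger and A. Naber, \emph{Quantitative stratification and the regularity of harmonic maps and minimal currents}, Comm. Pure Appl. Math. \textbf{66} (2013).

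\bibitem[Cui26]{Cui26} H. Cui, \emph{Laplacian algebras and subcalibrations for minimal hypercones}, arXiv:2609.17217.

\bibitem[Cyl26a]{Cyl26a} \emph{Uniqueness of the tangent cone $C_{3,3}\times\R^k$}, arXiv:2612.27715.

\bibitem[Cyl26b]{Cyl26b} \emph{Cylindrical Simons cones at singular points and at infinity}, arXiv:2612.29313.

\bibitem[DM14]{DM14} G. De Philippis and F. Maggi, \emph{Sharp stability inequalities for the Plateau problem}, J. Differential Geom. \textbf{96} (2014).

\bibitem[DMS23]{DMS23} C. De Lellis, P. Minter, and A. Skorobogatova, \emph{The fine structure of the singular set of area-minimizing integral currents III}, preprint (2023); with Parts I and II by C. De Lellis and A. Skorobogatova.

\bibitem[DP09]{DP09} G. De Philippis and E. Paolini, \emph{A short proof of the minimality of Simons cone}, Rend. Semin. Mat. Univ. Padova \textbf{121} (2009).

\bibitem[EM24]{EM24} N. Edelen and P. Minter, \emph{Uniqueness of regular tangent cones for immersed stable hypersurfaces}, preprint (2024).

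\bibitem[FKM81]{FKM81} D. Ferus, H. Karcher, and H. F. M\"unzner, \emph{Cliffordalgebren und neue isoparametrische Hyperfl\"achen}, Math. Z. \textbf{177} (1981).

\bibitem[FTW26]{FTW26} B. Firester, R. Tsiamis, and Y. Wang, \emph{Uniqueness of cylindrical tangent cones $C_{p,q}\times\R$}, Calc. Var. Partial Differential Equations (2026).

\bibitem[HS85]{HS85} R. Hardt and L. Simon, \emph{Area minimizing hypersurfaces with isolated singularities}, J. Reine Angew. Math. \textbf{362} (1985).

\bibitem[KW23]{KW23} B. Krummel and N. Wickramasekera, \emph{Analysis of singularities of area minimizing currents}, series of preprints (2023--2026).

\bibitem[Li26]{Li26} Y. Li, \emph{Uniqueness of tangent cones with immersed special Legendrian links}, arXiv:2610.10790.

\bibitem[Loh18]{Loh18} J. Lohkamp, \emph{Hyperbolic unfoldings of minimal hypersurfaces}, Anal. Geom. Metr. Spaces \textbf{6} (2018).

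\bibitem[Niu26]{Niu26} G. Niu, \emph{Strict stability and strict minimality of regular area-minimizing hypercones: a quantitative characterization}, arXiv:2608.27398.

\bibitem[Sim83a]{Sim83a} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. \textbf{118} (1983).

\bibitem[Sim83b]{Sim83b} L. Simon, \emph{Lectures on geometric measure theory}, Australian National University, 1983.

\bibitem[Sim94]{Sim94} L. Simon, \emph{Uniqueness of some cylindrical tangent cones}, Comm. Anal. Geom. \textbf{2} (1994).

\bibitem[Sz\'e26]{Sze26} G. Sz\'ekelyhidi, \emph{Uniqueness of certain cylindrical tangent cones}, Invent. Math. (2026).

\end{thebibliography}
\end{document}
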